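\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\pf}{\textit{Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}

\begin{document}

\title{A Galois interpretation of all $\infty$-topoi\\ by a single abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
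By a theorem of Joyal and Tierney, every Grothendieck topos is the category of equivariant sheaves on a localic groupoid. For $\infty$-topoi one expects to need higher groups and groupoids. We prove that one ordinary abelian group is enough: every $\infty$-topos, hypercomplete or not, is the $\infty$-category of equivariant stacks for a continuous action of the additive group of the Hilbert space $\ell^2$ on a locale. A separable Banach space has this property if and only if its dimension is infinite. In particular, the Joyal--Tierney theorem holds for $\infty$-topoi with ordinary localic groupoids, and every Grothendieck topos is presented by an action groupoid.
\end{abstract}

\def\abstractname{R\'esum\'e}
\begin{abstract}
Tout $\infty$-topos est l'$\infty$-cat\'egorie des champs \'equivariants pour une action continue du groupe additif de l'espace de Hilbert $\ell^2$ sur un locale. Un espace de Banach s\'eparable a cette propri\'et\'e si et seulement s'il est de dimension infinie. Le th\'eor\`eme de Joyal--Tierney vaut donc pour les $\infty$-topos avec des groupo\"{\i}des ordinaires.
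\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Let $(K,x)$ be a pointed connected $CW$ complex. To\"en proved in \cite{to} that the locally constant stacks on $K$ are the representations of the loop group $\Omega_xK$, and that this group is recovered as the endomorphisms of the fibre functor at $x$. He closed by asking for a Galois, or multi-Galois, theory of higher categories containing this result. The largest class that such a theory can hope to cover is the class of all $\infty$-topoi, and we prove a Galois theorem for this whole class. Contrary to what loop groups suggest, it involves no higher group. The group is an ordinary topological group, it is abelian, and it is the same for all $\infty$-topoi.

If a group $V$ acts continuously on a locale $X$, its $\infty$-category of \textit{equivariant stacks} is the limit along inverse images
$$\Sh_V(X):=\lim_{[k]\in\Delta}\Sh(V^k\times X).$$
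Our main result (see Thm.~\ref{main} and Prop.~\ref{sharp}) is the following.

\medskip
\noindent\textbf{Theorem.} \textit{Let $V$ be a separable real Banach space of infinite dimension, for instance $\ell^2$. An $\infty$-category is an $\infty$-topos if and only if it is equivalent to $\Sh_V(X)$ for some continuous action of $V$ on a locale $X$. This fails for every $V$ of finite dimension.}
\medskip

The $\infty$-topos need not have points, nor be hypercomplete, nor be generated by truncated objects. The theorem applies, for example, to the $\infty$-topos of parametrized spectra \cite{ho2}, whose truncated objects are just those of a point.

\begin{center}\textit{The theorem of Joyal and Tierney}\end{center}

Grothendieck's Galois theory identifies certain pointed topoi with categories of sets acted on by a profinite group. Joyal and Tierney \cite{jt} extended it to all Grothendieck topoi. They replace the point by a locale $G_0$ covering the topos, and the group by the open localic groupoid $G_1\rightrightarrows G_0$, where $G_1$ is the fibre product of $G_0$ with itself over the topos.

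This argument does not pass to $\infty$-topoi. For the locally constant stacks on $K$, covered by the point $x$, the fibre product is the homotopy type $\Omega_xK$, which is in general not a locale. Our theorem shows that the statement of Joyal and Tierney nevertheless remains true as it stands, and that the groupoid can be taken of the form $V\times X\rightrightarrows X$. To our knowledge the last assertion is new even for ordinary topoi (see Cor.~\ref{cjt}).

\begin{center}\textit{Equivariant stacks and fibre functors}\end{center}

Since $V$ is contractible, equivariance is a property of a stack: it must be constant along the orbits. So the higher homotopy does not come from the group. It comes from the way in which orbits approach one another. Each point $x$ of $X$ defines a fibre functor $\omega_x$ on $\Sh_V(X)$, and the counterpart of To\"en's formula is (see Prop.~\ref{refl})
$$\Map(\omega_x,\omega_y)\simeq\lim_{U\ni x}\ \Sing\{v\in V \mid v\cdot y\in U\}.$$
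For example, let $\RR^2$ act by translations on $S^2=\RR^2\cup\{\infty\}$. The vectors which carry $0$ close to $\infty$ form the outside of a large disc, so that $\Map(\omega_\infty,\omega_0)\simeq S^1$. In higher dimension the outside of a disc can be replaced by the far part of any open cone, and open cones have arbitrary finite homotopy types.

\begin{center}\textit{Outline of the proof}\end{center}

There are three steps.

We first describe an $\infty$-topos by finite monodromy data (Thm.~\ref{tfin}). It consists of the presheaves on an $\infty$-category $C$ which are right Kan extended from each member of a family of sieves of $C$. Here $C$ is \textit{locally finite}: its mapping spaces are finite complexes, and each object has no non-trivial endomorphism and maps to only finitely many others. This finiteness is what allows a fixed separable group to present $\infty$-topoi of any size.

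We then realize $C$ by a topological category whose mapping spaces are open cones in Euclidean spaces, and whose composition is concatenation of coordinates (Thm.~\ref{tcone}).

Finally we take one Euclidean space for each object of $C$ and glue these spaces along the cones. The constructible stacks on the result are the presheaves on $C$. Translations are not continuous on this space, because they do not preserve the cones. We shrink the cones by a margin $r$, which does not change their homotopy types, and obtain a tower of spaces $X_r$. A translation of length less than $s$ maps $X_{r+s}$ continuously to $X_r$, so $V$ acts on the limit of the tower in locales. Its equivariant stacks are the presheaves on $C$ (Thm.~\ref{teq}). The sieves give invariant opens, and their intersection is the locale we want.

\begin{center}\textit{Organization of the paper}\end{center}

Section 1 collects preliminaries on locales, equivariant stacks and locally finite categories. Section 2 carries out the three steps. Section 3 deduces the theorem, its sharpness and its corollaries.

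\begin{center}\textit{Relations with other works}\end{center}

The Galois theory of \cite{to} was developed by To\"en--Vezzosi \cite{tv}, Lurie \cite[App.~A]{ha} and Hoyois \cite{ho1}. These works classify the locally constant objects of an $\infty$-topos. Treumann \cite{tr}, Lurie \cite[\S A.9]{ha} and Barwick--Glasman--Haine \cite{bgh} classify constructible objects by categories of exit paths, and our Prop.~\ref{pcons} is a simple statement of that kind. The general theory of presentations of $\infty$-topoi is found in \cite{htt,abfj}.

For ordinary topoi the closest results, besides \cite{jt} (see also \cite{mw}), are the following. Freyd \cite{fr} realizes every Grothendieck topos as an exponential variety in a topos which is localic over the continuous $\mathrm{Aut}(\mathbb{N})$-sets. The idea that one group can serve for all topoi is his, although the topos is there a subcategory of a category of equivariant sheaves. Joyal and Moerdijk \cite{jm1,jm2} cover every topos by a locale with the same cohomology, and describe the topos by paths in that locale. Butz and Moerdijk \cite{bm} obtain topological groupoids when there are enough points. Sites without endomorphisms appear for ordinary topoi in \cite{mc}, and the proof of Lem.~\ref{lplus} is a form of Grothendieck's plus construction.

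\begin{center}\textit{Notations and conventions}\end{center}

We use the language of \cite{htt}, and \textit{category} means $\infty$-category. We write $\cS$ for the category of spaces, and call a space \textit{finite} if it has the homotopy type of a finite $CW$ complex. For $A$ small, $\cP(A)$ is the category of presheaves of spaces and $h_a$ is the presheaf represented by $a$. A functor $\rho:B\to A$ gives a restriction $\rho^*$ with left adjoint $\rho_!$. A functor $u:A\to\cE$ to an $\infty$-topos gives a colimit-preserving functor $u_!:\cP(A)\to\cE$ with right adjoint $u^*$.

A \textit{sieve} of $A$ is a full subcategory containing every object that maps to one of its objects. We identify sieves with subobjects of the final presheaf. A \textit{stack} on a locale is a sheaf of spaces; no hypercompletion is applied. The norm $|\cdot|$ on $\RR^n$ is the supremum norm, and a \textit{cone} is a subset stable under multiplication by positive scalars.

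\section{Preliminaries}

\subsection{Locales and stacks}

We shall use the following facts.

\begin{enumerate}
\item[(L1)] The functor $X\mapsto\Sh(X)$ from locales to $\infty$-topoi is fully faithful and preserves limits \cite[\S 6.4.5]{htt}. The product of two $\infty$-topoi is their tensor product as presentable categories \cite[4.8.1.19]{ha}.

\item[(L2)] If $X$ is the limit of a tower of locales $X_r$, with projections $p_r$, then $\Sh(X)$ is the limit of the $\Sh(X_r)$ along direct images, and $F\simeq\colim_rp_r^*p_{r*}F$ for every stack $F$. This follows from (L1) and \cite[6.3.3.1, 6.3.3.6]{htt}.

\item[(L3)] If $Y$ is the intersection of a family of open sublocales $j_i:U_i\to X$, direct image identifies $\Sh(Y)$ with the category of stacks $F$ on $X$ for which all the maps $F\to j_{i*}j_i^*F=F^{U_i}$ are equivalences. This follows from (L1) and \cite[6.3.3.4]{htt}.

\item[(L4)] The product of two topological spaces is also their product as locales if one of them is locally compact, not necessarily Hausdorff \cite[II.2.13]{jo}, or if both are Polish \cite{is,he}. In particular a separable Banach space is a group in locales.

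\item[(L5)] A map of stacks is an equivalence if it is so on a basis of opens stable under binary intersections. This is immediate from \v{C}ech descent.
\end{enumerate}

For any topological space $W$, the functor $O\mapsto\Sing(O)$ on open subsets extends to a colimit-preserving functor $s_!:\Sh(W)\to\cS$ \cite[\S A.3]{ha}. Its right adjoint is given by $(s^*K)(O)=\Map(\Sing(O),K)$.

\begin{lem}\label{lconv}
Let $W$ be a non-empty convex open subset of a Banach space.
\begin{enumerate}
\item The functor $s^*$ is the constant stack functor, and it is fully faithful.
\item For every locale $Z$, the inverse image along $\pr:W\times Z\to Z$ is fully faithful and has a left adjoint $\pr_!$.
\item For every map of locales $g:Z'\to Z$, the base change maps $\pr_!(1\times g)^*\to g^*\pr_!$ and $\pr^*g_*\to(1\times g)_*\pr^*$ are equivalences.
\end{enumerate}
\end{lem}

\pf On a contractible topological space, the sections of the constant stack with value $K$ form the space $K$ \cite[\S A.2]{ha}. So the natural map from the constant stack to $s^*K$ is an equivalence on convex opens, and (L5) applies. Taking global sections gives full faithfulness.

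Both functors of the adjunction $(s_!,s^*)$ preserve colimits. By (L1), tensoring it with $\Sh(Z)$ gives an adjunction $(\pr_!,\pr^*)$ with invertible counit, natural with respect to $g^*$. This proves (2) and the first half of (3). The second half follows by passing to right adjoints. \epf

\subsection{Equivariant stacks}

In this paragraph $V$ is a separable Banach space of any dimension. A \textit{$V$-locale} is a locale $X$ with an action $\mu:V\times X\to X$ in the category of locales. The category $\Sh_V(X)$ is the limit of the categories of stacks on the nerve of the action groupoid. It is an $\infty$-topos by \cite[6.3.2.3]{htt}.

\begin{df}
A stack $F$ on a $V$-locale is invariant if $\mu^*F$ lies in the essential image of $\pr^*$.
\end{df}

Restricting to $\{0\}\times X$, we see that this means $\mu^*F\simeq\pr^*F$.

\begin{prop}\label{pinv}
The forgetful functor identifies $\Sh_V(X)$ with the full subcategory of $\Sh(X)$ formed by the invariant stacks. This subcategory is stable under limits and colimits. Direct and inverse images along equivariant maps preserve invariant stacks.
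\end{prop}

\pf Each of the $k+1$ vertex maps $V^k\times X\to X$ is the projection composed with an automorphism, so its inverse image is fully faithful. Let $D^k\subset\Sh(V^k\times X)$ be the essential image of the invariant stacks. It does not depend on the vertex, since any two vertices are joined by an edge. The $D^k$ thus form a cosimplicial full subcategory in which all functors are equivalences, and which contains the components of every object of the limit. As $\Delta$ is weakly contractible, the limit is $D^0$.

The functors $\mu^*$ and $\pr^*$ preserve limits and colimits and $\pr^*$ is fully faithful, which gives the stability. Let $g$ be equivariant. The case of $g^*$ is clear. Write $\mu=\pr\circ\theta$, where the automorphism $\theta(v,x)=(v,v\cdot x)$ commutes with $1\times g$. For $F$ invariant, Lem.~\ref{lconv} gives
$$\mu^*g_*F\simeq(1\times g)_*\mu^*F\simeq(1\times g)_*\pr^*F\simeq\pr^*g_*F.$$ \epf

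From now on we regard $\Sh_V(X)$ as a subcategory of $\Sh(X)$.

\begin{prop}\label{refl}
The inclusion $\Sh_V(X)\subset\Sh(X)$ has the left adjoint $L=\pr_!\mu^*$. If $x,y$ are points of $X$ and $\omega_x,\omega_y:\Sh_V(X)\to\cS$ are their stalk functors, then
$$\Map(\omega_x,\omega_y)\simeq\lim_{U\ni x}\ \Sing\{v\in V\mid v\cdot y\in U\}.$$
\end{prop}

\pf By base change, $\mu^*LF$ is obtained by pulling $F$ back along $(w,v,x)\mapsto(w+v)\cdot x$ and applying $\pr_!$ in the variable $w$. The change of variable $w\mapsto w+v$ identifies it with $\pr^*LF$. So $LF$ is invariant. For $G$ invariant we have natural equivalences
$$\Map(LF,G)\simeq\Map(\mu^*F,\pr^*G)\simeq\Map(\mu^*F,\mu^*G)\simeq\Map(F,G).$$
It follows that $\omega_x\simeq\colim_{U\ni x}\Map(LU,-)$, so that $\Map(\omega_x,\omega_y)\simeq\lim_U\omega_y(LU)$ by the Yoneda lemma. Base change along $y$ computes $\omega_y(LU)$. \epf

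\subsection{Locally finite categories}

\begin{df}
A small category $C$ is locally finite if its mapping spaces are finite, the spaces $\Map(c,c)$ are contractible, and each object maps to only finitely many isomorphism classes of objects.
\end{df}

In such a category, two objects which map to each other are isomorphic. A poset is locally finite in this sense if each element has finitely many elements above it.

For a set $\fF$ of sieves of $C$, let $\cP(C,\fF)$ be the category of presheaves $F$ such that $F\to F^U$ is an equivalence for all $U\in\fF$. It is the localization of $\cP(C)$ at the maps $h_c\times U\to h_c$. The localization functor $\ell$ inverts every map of presheaves which is an equivalence on the objects of some $U\in\fF$.

\begin{lem}\label{lposet}
For every small category $A$ there exist a locally finite poset $B$ and a functor $\rho:B\to A$ such that $\rho^*$ is fully faithful.
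\end{lem}

\pf Every small category is a localization of a poset (\cite{bk}, \cite[\S 6.3]{ker}), and restriction along a localization is fully faithful. So we may assume that $A$ is a poset. Let $B$ be the set of non-empty finite chains of $A$, ordered by reverse inclusion, and let $\rho=\min$.

The space $(\rho_!\rho^*F)(a)$ is the colimit of the $F(\min b)$ over the chains $b$ with $a\leq\min b$, ordered by inclusion. The chains with minimum $a$ form a reflective, hence cofinal, subposet, the reflection being $b\mapsto b\cup\{a\}$. This subposet has a least element and the diagram is constant on it. Thus the counit $\rho_!\rho^*F\to F$ is an equivalence. \epf

To \textit{attach a cell} to a functor $C\to\cS$ is to form a pushout along a projection $S^{m-1}\times\Map(d,-)\to\Map(d,-)$, where $m\geq0$ and $S^{-1}=\emptyset$.

\begin{lem}\label{lcell}
Let $C$ be locally finite. Let $Q:C\to\cS$ be a functor whose values are finite, and empty outside finitely many isomorphism classes. Then $Q$ is obtained from the empty functor by attaching finitely many cells.
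\end{lem}

\pf List the classes where $Q$ is non-empty as $d_1,\dots,d_r$, so that there is no map $d_j\to d_i$ for $i<j$. Suppose that $Q'$ is built from finitely many cells and that $Q'\to Q$ is an equivalence at $d_1,\dots,d_{j-1}$. The spaces $Q'(d_j)$ and $Q(d_j)$ are finite, so the second is obtained from the first by attaching finitely many ordinary cells. Attach the corresponding cells to $Q'$, with $d=d_j$. This corrects the value at $d_j$ and does not change the values at $d_1,\dots,d_{j-1}$. After $r$ steps we have an equivalence. \epf

\section{Classifications of $\infty$-topoi}

This section has three parts. We pass from $\infty$-topoi to locally finite categories, from these to categories of cones, and from cones to actions on locales.

\subsection{$\infty$-Topoi and locally finite categories}

\begin{thm}\label{tfin}
Every $\infty$-topos $\cE$ is equivalent to $\cP(C,\fF)$ for some locally finite category $C$ and some set $\fF$ of sieves of $C$.
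\end{thm}

Call a functor $u:A\to\cE$, with $A$ small, a \textit{presentation} if $u_!$ is left exact and $u^*$ is fully faithful. Presentations exist by the definition of an $\infty$-topos. The maps inverted by $u_!$ will be called \textit{local equivalences}.

We shall enlarge a presentation by new objects on which sheafification takes a single step. We then repeat this countably many times and keep only the new objects. Fix a presentation $u:A\to\cE$, and $\rho:B\to A$ as in Lem.~\ref{lposet}.

\begin{lem}\label{lapp}
There exist a cofiltered poset $\Sigma\neq\{1\}$ with greatest element $1$, and a functor $R:\Sigma\times B\to\cP(A)$, with the following properties.
\begin{enumerate}
\item We have $R(1,-)=h\circ\rho$, and the maps $R(\sigma,b)\to R(1,b)$ are local equivalences.
\item For each $b\in B$, the functor $Z\mapsto\colim_\sigma\Map(R(\sigma,b),Z)$ inverts local equivalences.
\end{enumerate}
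\end{lem}

\pf Let $\cW$ be the full subcategory of $\Fun(B,\cP(A))_{/h\rho}$ formed by the objectwise local equivalences. It is stable under finite limits, and it is accessible \cite[5.4.6.6]{htt}. So it has a small full subcategory $\cW_0$, stable under finite limits, such that every object of $\cW$ receives a map from an object of $\cW_0$.

For $W\in\cW$, the filtered colimit $\colim_{R\in\cW_0^{op}}\Map_{\cW}(R,W)$ is contractible. Indeed it is non-empty, and a map $S^k\to\Map_{\cW}(R,W)$ becomes null-homotopic on any $R'\in\cW_0$ mapping to $R\times_{W^{S^k}}W$.

Consider the left exact functor $\Theta=\colim_{R\in\cW_0^{op}}\Map(R,-)$ on $\Fun(B,\cP(A))$. Let $Y\to Y'$ be an objectwise local equivalence, and take a point of $\Theta(Y')$, represented by $R_0\to Y'$. Put $W=R_0\times_{Y'}Y$, an object of $\cW$. The fibre of $\Theta(Y)\to\Theta(Y')$ at this point is a fibre of the map $\colim\Map_{\cW}(R,W)\to\colim\Map_{\cW}(R,R_0)$, hence is contractible. So $\Theta$ inverts objectwise local equivalences.

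Choose a cofinal functor from a filtered poset to $\cW_0^{op}$ \cite[\S 5.3.1]{htt}. Let $\Sigma$ be the opposite poset with a new greatest element, which we send to $h\rho$. This gives $R$ and (1). The right adjoint $b_*$ of evaluation at $b$ sends $Z$ to the diagram equal to $Z$ on the elements $\leq b$ and final elsewhere. It preserves local equivalences, and the functor in (2) is $\Theta b_*$. \epf

Let $B^{lex}$ be the free completion of $B$ under finite limits. It is the opposite of the full subcategory of $\Fun(B,\cS)$ generated under finite colimits by the corepresentable functors. Hence, for $k\in B^{lex}$, the spaces $\Map(k,b)$ are finite, and empty for all but finitely many $b\in B$. They are all empty if $k$ is the final object $*$.

Extend $R$ to $\Sigma\times B^{lex}$ so that it is left exact in the second variable. The maps $R(\sigma,k)\to R(1,k)$ are still local equivalences. Let $A'$ be the comma category of quadruples
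$$(a,\sigma,k,x),\qquad a\in A,\quad\sigma\in\Sigma,\quad k\in B^{lex},\quad x:h_a\to R(\sigma,k).$$
It has projections $\pi:A'\to A$ and $q:A'\to\Sigma\times B^{lex}$. Define functors $\iota:A\to A'$ and $\varphi:B\to A'$ by
$$\iota(a)=(a,1,*,\,h_a\to*),\qquad\varphi(b)=(\rho b,1,b,\mathrm{id}).$$
Let $U_\sigma=q^*h_{(\sigma,*)}$. It is the sieve of objects whose second component is at most $\sigma$.

\begin{lem}\label{lstep}
\begin{enumerate}
\item The functor $\iota$ is a fully faithful right adjoint of $\pi$.
\item We have $h_{\varphi b}\simeq q^*h_{(1,b)}$. In particular $\varphi$ is fully faithful and $\Map(\iota a,\varphi b)=\emptyset$.
\item For $Z\in\cP(A)$ there are natural equivalences
$$\pi_!(\pi^*Z\times U_\sigma)\simeq Z,\qquad\pi_!(\pi^*Z\times h_{\varphi b}\times U_\sigma)\simeq Z\times R(\sigma,b).$$
\item The functor $u'=u\pi$ is a presentation.
\end{enumerate}
\end{lem}

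Here and below we use the following notation. If $D$ is a full subcategory of the source of $u$, we write $u_D(F)=(u|_D)_!(F|_D)$. This is the colimit of $u$ over the elements of $F$ lying above $D$. It preserves colimits in $F$ and filtered unions in $D$, and $u_D(h_d)\simeq u(d)$ for $d\in D$.

\medskip
\pf Assertions (1) and (2) are read off from the mapping spaces of a comma category.

The functor $\pi$ is a cartesian fibration, and its fibre at $a$ is the category of elements of $R(-,-)(a)$. So $(\pi_!F)(a)$ is the colimit of $F$ over the opposite of this fibre. This gives
$$\pi_!(\pi^*Z\times q^*h_{(\sigma,k)})\simeq Z\times R(\sigma,k),$$
and (3) consists of the cases $k=*$ and $k=b$.

By (1), $u'^*=\pi^*u^*$ is fully faithful. It remains to see that $u'_!$ is left exact. Let $A'_\sigma\subset A'_{\geq\sigma}$ be the full subcategories of $A'$ where the second component is equal to $\sigma$, respectively at least $\sigma$. Since $A'$ is the filtered union of the $A'_{\geq\sigma}$, it suffices to prove that each $u'_{A'_{\geq\sigma}}$ is left exact.

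The restriction $\pi_\sigma:A'_\sigma\to A$ is a cartesian fibration whose fibres have finite limits. So $\pi_{\sigma!}$ is computed by filtered colimits and is left exact, and the same holds for $u'_{A'_\sigma}$. We claim that $u'_{A'_\sigma}\to u'_{A'_{\geq\sigma}}$ is an equivalence of functors on $\cP(A'_{\geq\sigma})$. It is enough to test it on the presheaf represented by an object $(a,\sigma',k,x)$ with $\sigma'\geq\sigma$. The restriction of this presheaf to $A'_\sigma$ is
$$\pi_\sigma^*h_a\times_{\pi_\sigma^*R(\sigma',k)}q^*h_{(\sigma,k)}.$$
Its image by $\pi_{\sigma!}$ is $h_a\times_{R(\sigma',k)}R(\sigma,k)$. The map to be tested is the image by $u_!$ of the projection of this object to $h_a$, which is a local equivalence. \epf

We now iterate. Starting from any presentation $u_0:A_0\to\cE$, put $A_{m+1}=A'_m$, and denote by $B_m,\rho_m,\Sigma_m,R_m,\varphi_m,U_{m,\sigma}$ the data used at step $m$. Let $A_\infty$ be the union of the $A_m$ along the functors $\iota$. The inclusion of $A_m$ in $A_\infty$ has a left adjoint $\pi_m$, and $u:=u_m\pi_m$ does not depend on $m$.

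We regard $\cP(A_m)$ as a full subcategory of $\cP(A_\infty)$ by means of $\pi_m^*$. This embedding preserves limits, colimits and representable presheaves, and $u_!$ restricts to $u_{m!}$ on its image.

Put $C_m=\varphi_m(B_m)\subset A_{m+1}$, and let $C$ be the full subcategory of $A_\infty$ spanned by all the $C_m$. By Lem.~\ref{lstep}(2), an object $c\in C_l$ has no map to $C_m$ for $m>l$. For $m\leq l$ we have $\Map(c,\varphi_mb)\simeq\Map(k,b)$, where $k\in B_m^{lex}$ is the third component of $\pi_{m+1}c$. Moreover $C_l\simeq B_l$ is a poset. Therefore \textit{$C$ is locally finite}.

Let $\Sigma_\infty$ be the cofiltered poset of sequences $\sigma\in\prod_m\Sigma_m$ with almost all terms equal to $1$. For such a sequence put $U_\sigma=\prod_mU_{m,\sigma_m}$. This is a sieve of $A_\infty$. It belongs to some $\cP(A_m)$, and $u_!U_\sigma\simeq*$ by Lem.~\ref{lstep}(3) and (4). We define
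$$\fF=\{U_\sigma\cap C\mid\sigma\in\Sigma_\infty\}.$$
Observe that if $\sigma_m\neq1$, then $U_\sigma$ contains no object of $C_0\cup\dots\cup C_m$.

\begin{lem}\label{ldense}
For $Z\in\cP(A_m)$, the map $u_C(Z)\to u_!Z$ is an equivalence.
\end{lem}

\pf For $Y\in\cP(A_l)$, the map $u_{C_l}(Y)\to u_!Y$ is the image by $u_{l!}$ of the counit $\rho_{l!}\rho_l^*Y\to Y$, so it is an equivalence. Put $C_{\leq l}=C_0\cup\dots\cup C_l$. The objects of $C_j$ with $j<l$ lie in $A_l$, so $u_{C_l}\to u_{C_{\leq l}}$ is an equivalence on the presheaves that they represent. It is also an equivalence on those represented by objects of $C_l$, hence on all of $\cP(C_{\leq l})$. Thus $u_{C_{\leq l}}(Z)\to u_!Z$ is an equivalence for all $l\geq m$, and we pass to the colimit. \epf

\begin{lem}\label{lplus}
If $Z\to Z'$ is a local equivalence in $\cP(A_m)$, then $\ell$ inverts $Z|_C\to Z'|_C$.
\end{lem}

\pf In $\cP(A_\infty)$, put $Z^+=\colim_{\sigma\in\Sigma_\infty^{op}}Z^{U_\sigma}$. The map $Z\to Z^{U_\sigma}$ is an equivalence on $U_\sigma$, so $\ell$ inverts $Z|_C\to Z^+|_C$. The same holds for $Z'$. By the observation above, it is enough to show that $Z^+\to Z'^+$ is an equivalence at each $c=\varphi_l(b)$ with $l\geq m$.

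Put $U_{\sigma}^{<l}=\prod_{j<l}U_{j,\sigma_j}\in\cP(A_l)$. Apply the first formula of Lem.~\ref{lstep}(3) at the steps $j>l$, and then the second one at step $l$. We get $\pi_{l!}(h_c\times U_\sigma)\simeq U_\sigma^{<l}\times R_l(\sigma_l,b)$, naturally in $\sigma$. Hence
$$Z^+(c)\simeq\colim_{\sigma_0,\dots,\sigma_{l-1}}\ \colim_{\sigma_l}\ \Map_{\cP(A_l)}\big(U_\sigma^{<l}\times R_l(\sigma_l,b),Z\big).$$
Fix $\sigma_0,\dots,\sigma_{l-1}$. The monomorphism $U_\sigma^{<l}\to*$ is a local equivalence. By Lem.~\ref{lapp}(2), $R_l(\sigma_l,b)$ maps to $U_\sigma^{<l}$ for $\sigma_l$ small enough, and the factor $U_\sigma^{<l}$ can then be omitted. So the inner colimit is $\colim_{\sigma_l}\Map(R_l(\sigma_l,b),Z)$, and this functor of $Z$ inverts local equivalences. \epf

\textit{Proof of Theorem \ref{tfin}:} Let $w=u|_C$. By Lem.~\ref{ldense} and the left exactness of the $u_{m!}$, we have
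$$w_!(h_c\times U_\sigma|_C)\simeq u_!(h_c\times U_\sigma)\simeq w(c).$$
So $w^*$ takes values in $\cP(C,\fF)$. For $e\in\cE$, the presheaf $w^*e$ is the restriction to $C$ of $u_0^*e\in\cP(A_0)$. By Lem.~\ref{ldense} the counit $w_!w^*e\to e$ is an equivalence, and $w^*$ is fully faithful.

Apply Lem.~\ref{lplus} to the unit $Z\to u_m^*u_{m!}Z$. It gives an equivalence $\ell(Z|_C)\simeq w^*u_{m!}Z$, natural in $Z\in\cP(A_m)$. The left side preserves colimits and $u_{m!}$ is a localization, so $w^*:\cE\to\cP(C,\fF)$ preserves colimits. The map $\ell F\to w^*w_!F$ is therefore a transformation between colimit-preserving functors on $\cP(C)$. The case $Z=h_c$ shows that it is an equivalence on representable presheaves. So it is always an equivalence, and $w^*$ is essentially surjective. \epf

\subsection{Locally finite categories and cones}

\begin{df}\label{dcone}
A conical category $T$ consists of a set of objects, an integer $n(c)\geq0$ for each object, and an open cone $T(c',c)\subset\RR^{n(c')-n(c)}$ whenever $n(c)<n(c')$. We put $T(c,c)=\RR^0$, and $T(c',c)=\emptyset$ in all other cases. We require that for $n(c)\leq n(c')$, $y\in T(c'',c')$ and $x\in\RR^{n(c')-n(c)}$,
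\begin{equation}\label{star}
(x,y)\in T(c'',c)\iff x\in T(c',c).
\end{equation}
\end{df}

The implication from right to left makes $T$ a topological category, with concatenation as composition. We also write $T$ for the associated $\infty$-category. The other implication will give a basis of opens stable under intersection. This is what allows us to compute with stacks without hypercompleting.

\begin{thm}\label{tcone}
Every locally finite category is equivalent to a conical category.
\end{thm}

A \textit{conical module} over $T$ is an integer $N\geq0$ with open cones $M(c)\subset\RR^{N-n(c)}$ for $n(c)<N$, where we put $M(c)=\emptyset$ otherwise, such that (\ref{star}) holds with $M$ in place of $T(c'',-)$. It defines a functor $T\to\cS$.

\begin{lem}\label{lhandle}
A functor obtained by attaching a cell to a conical module is equivalent to a conical module.
\end{lem}

\pf The cell is given by an object $d$ and a continuous map $\psi:S^{m-1}\to M(d)$, where $S^{m-1}$ is the unit sphere of $\RR^m$. Multiplying all the $M(c)$ by a Euclidean space, we may assume that $N>n(d)$. Choose $\epsilon>0$ such that $M(d)$ contains the $\epsilon$-neighbourhood of the image of $\psi$. Extend $\psi$ to $\RR^m\to\RR^{N-n(d)}$ by $\psi(0)=0$ and $\psi(y)=|y|\,\psi(y/|y|)$. Consider the open cone
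$$H=\big\{(z,y,t)\in\RR^{N-n(d)}\times\RR^m\times\RR\ \big|\ |z-\psi(y)|<\epsilon|y|+\max(-t,0)\big\}.$$
It is a bundle of open balls over the complement of the closed ray $\{y=0,\ t\geq0\}$, so it is contractible. The part $H_+=H\cap\{t>0\}$ is a bundle of open balls over $\{y\neq0,\ t>0\}$, so $y\mapsto(\psi(y),y,1)$ is a homotopy equivalence $S^{m-1}\to H_+$. Since $M(d)$ is a cone, $H_+$ is contained in $M(d)\times\RR^m\times\RR_{>0}$.

Put $N'=N+m+1$ and
$$M'(c)=\big(M(c)\times\RR^m\times\RR_{>0}\big)\ \cup\ \big(T(d,c)\times H\big).$$
Where $t>0$, the set $M'(c)$ coincides with the first term, and (\ref{star}) follows from the same property of $M$. Where $t\leq0$ it coincides with the second term, and (\ref{star}) follows from the same property of $T(d,-)$. So $M'$ is a conical module.

The two terms are open subfunctors of $M'$, with intersection $T(d,-)\times H_+$. Hence $M'$ is the homotopy pushout of $M\leftarrow T(d,-)\times S^{m-1}\to T(d,-)$, as required. \epf

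\textit{Proof of Theorem \ref{tcone}:} Let $C$ be locally finite. Choose one object in each isomorphism class, sort these objects by the number of classes to which they map, and refine this to a well-ordering $(c_\alpha)$. Then $c_\alpha$ maps to $c_\beta$ only if $\beta\leq\alpha$. We construct by induction an increasing family of conical categories $T_{<\alpha}$, with compatible equivalences to the full subcategories $C_{<\alpha}$ spanned by the $c_\beta$ with $\beta<\alpha$. At limit ordinals we take unions.

The object $c_\alpha$ has a contractible space of endomorphisms and receives no map from $C_{<\alpha}$. So $C_{<\alpha+1}$ is a correspondence from a point to $C_{<\alpha}$ \cite[\S 2.3.1]{htt}. It is determined, up to equivalence under $C_{<\alpha}$, by the functor $\Map(c_\alpha,-):C_{<\alpha}\to\cS$. By Lem.~\ref{lcell} and Lem.~\ref{lhandle}, this functor is equivalent to a conical module $(N,M)$ over $T_{<\alpha}$. Put $n(c_\alpha)=N$, $T(c_\alpha,c_\beta)=M(c_\beta)$ and $T(c_\beta,c_\alpha)=\emptyset$ for $\beta<\alpha$. This is a conical category, and the equivalence extends to it. \epf

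\subsection{Cones and equivariant stacks}

In this paragraph $T$ is a conical category and $V$ is a separable Banach space of infinite dimension.

\begin{thm}\label{teq}
There is a $V$-locale $X$ such that $\Sh_V(X)\simeq\cP(T)$.
\end{thm}

For an integer $r\geq0$, let $T_r(c',c)$ be the open set of those $x$ such that the closed ball of centre $x$ and radius $r$ lies in $T(c',c)$. Balls for the supremum norm are products, so the $T_r(c',c)$ again satisfy (\ref{star}). They form a decreasing sequence of topological subcategories of $T=T_0$.

The inclusions $T_r\subset T$ are equivalences of $\infty$-categories. Indeed, dilations of ratio at least $1$ preserve both $T(c',c)$ and $T_r(c',c)$, and a large dilation carries any given compact subset of the first into the second.

Consider the set $\coprod_c\RR^{n(c)}$, whose summands we call \textit{strata}. Let $X_r$ be this set with the following topology. A subset $U=\coprod U_c$ is open if each $U_c$ is open in $\RR^{n(c)}$ and
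\begin{equation}\label{open}
U_c\times T_r(c',c)\subset U_{c'}\quad\text{for all }c,c'.
\end{equation}
An open subset $O$ of the stratum $\RR^{n(c)}$ has a smallest open neighbourhood in $X_r$, namely
$$\St_r(c,O)=\coprod_{c'}O\times T_r(c',c).$$
These sets form a basis. By (\ref{star}), for $n(c)\leq n(c')$ we have
\begin{equation}\label{inter}
\St_r(c,O)\cap\St_r(c',O')=\St_r\big(c',\,O'\cap(O\times T_r(c',c))\big).
\end{equation}
If $O$ is replaced by a compact set, the formula for $\St_r$ defines a quasi-compact subset. So $X_r$ is locally compact.

For any topological space $Z$, the opens of $Z\times X_r$ have the same description (\ref{open}), with $U_c$ open in $Z\times\RR^{n(c)}$. The sets $\St_r(c,O)$ make sense for $O$ open in $Z\times\RR^{n(c)}$, and (\ref{inter}) still holds. Denote by $i_c:Z\times\RR^{n(c)}\to Z\times X_r$ the inclusion.

\begin{lem}\label{lstrata}
For a stack $F$ on $Z\times X_r$ we have $(i_c^*F)(O)\simeq F(\St_r(c,O))$. The functors $i_c^*$ are jointly conservative.
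\end{lem}

\pf The right side is the inverse image of $F$ as a presheaf. It is already a stack, because $\St_r(c,-)$ preserves unions and binary intersections. The second assertion follows from (\ref{inter}) and (L5). \epf

Call a stack on $X_r$ \textit{constructible} if its restriction to every stratum is constant. By (\ref{open}), an open $U$ of $X_r$ defines a presheaf $\lambda(U):c\mapsto\Sing(U_c)$ on $T_r$. Colimits of presheaves are computed objectwise, so $\lambda$ extends to a colimit-preserving functor $\lambda_!:\Sh(X_r)\to\cP(T_r)$, with
\begin{equation}\label{eval}
(\lambda_!F)(c)\simeq s_!i_c^*F.
\end{equation}
Its right adjoint is given by $(\lambda^*G)(U)=\Map(\lambda(U),G)$.

\begin{prop}\label{pcons}
The functor $\lambda^*$ is an equivalence from $\cP(T_r)$ to the category of constructible stacks on $X_r$. For $r'\geq r$ the identity is a continuous map $g:X_{r'}\to X_r$, and $g^*$ and $g_*$ induce inverse equivalences between constructible stacks.
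\end{prop}

\pf The equivalence (\ref{eval}) has a mate $i_c^*\lambda^*G\to s^*G(c)$. On an open $O$ it is the evaluation map
$$\Map(\lambda(\St_r(c,O)),G)\to\Map(\Sing(O),G(c)).$$
Since $\lambda(\St_r(c,O))=\Sing(O)\times h_c$, this is an equivalence by the Yoneda lemma. Consequently $i_c^*$ and evaluation at $c$ carry the unit and the counit of $(\lambda_!,\lambda^*)$ to those of $(s_!,s^*)$. By Lem.~\ref{lconv}(1) and Lem.~\ref{lstrata}, the counit is always an equivalence, and the unit is an equivalence exactly on constructible stacks.

Continuity of $g$ is clear from (\ref{open}). For $U$ open in $X_r$, the presheaf $\lambda(U)$ on $T_r$ restricts on $T_{r'}$ to $\lambda(g^{-1}U)$. Since restriction $\cP(T_r)\to\cP(T_{r'})$ is an equivalence, we get $g_*\lambda^*(G|_{T_{r'}})\simeq\lambda^*G$ naturally in $G$. So $g_*$ induces an equivalence between constructible stacks. Its left adjoint $g^*$ preserves constructibility, and therefore induces the inverse. \epf

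Let $X$ be the limit of the tower $X_0\leftarrow X_1\leftarrow\cdots$ \textit{in the category of locales}, with projections $p_r$. We now define the action.

By the Hahn--Banach theorem there are vectors $e_1,e_2,\dots$ of $V$ and linear forms $\xi_1,\xi_2,\dots$ of norm $1$ with $\xi_i(e_j)=\delta_{ij}$. Let $v\in V$ act on the stratum $\RR^{n(c)}$ by translation by $(\xi_1(v),\dots,\xi_{n(c)}(v))$. Let $V_k$ be the open ball of radius $k\geq1$ in $V$. A translation of length less than $k$ carries $T_{r+k}(c',c)$ into $T_r(c',c)$. By the description of the opens of a product, the action therefore gives continuous maps
$$\mu_{k,r}:V_k\times X_{r+k}\longrightarrow X_r.$$
By (L4), their sources are also the products in locales. These maps are compatible as $r$ and $k$ vary. They define maps $V_k\times X\to X$, which glue to $\mu:V\times X\to X$.

To check associativity, we may restrict to $V_k\times V_l\times X$ and compose with $p_r$. The two maps to be compared then factor through $V_k\times V_l\times X_{r+k+l}$. This is a topological space by (L4), and they agree on its points. The unit axiom is checked in the same way. So $X$ is a $V$-locale.

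\medskip
\textit{Proof of Theorem \ref{teq}:} Call a stack $F$ on $X$ constructible if all the $p_{r*}F$ are. By (L2) and Prop.~\ref{pcons}, the constructible stacks on $X$ form a category equivalent to $\cP(T)$, and each of them satisfies $F\simeq p_0^*p_{0*}F$. We show that they are exactly the invariant stacks.

Suppose that $F$ is invariant. Fix $r$ and $c$, put $n=n(c)$, and identify $\RR^n$ with the span of $e_1,\dots,e_n$ in $V$. This subgroup changes only the first $n$ coordinates, so it preserves the open $U=p_r^{-1}\St_r(c,\RR^n)$. These coordinates define an $\RR^n$-equivariant map $\kappa:U\to\RR^n$, with $\kappa^{-1}(O)=p_r^{-1}\St_r(c,O)$. By Lem.~\ref{lstrata},
$$i_c^*p_{r*}F\simeq\kappa_*(F|_U).$$
By Prop.~\ref{pinv} this stack is invariant for the action of $\RR^n$ on itself. Restricting the invariance to $\RR^n\times\{0\}$ shows that it is constant. So $F$ is constructible.

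Conversely, suppose that $F=p_0^*F_0$ with $F_0$ constructible. The stack $G=\mu_{k,0}^*F_0$ on $V_k\times X_k$ is constant on each $V_k\times\RR^{n(c)}$. By Lem.~\ref{lconv}(3), the unit $G\to\pr^*\pr_!G$ is an equivalence on each of these subspaces. By Lem.~\ref{lstrata} it is an equivalence. Pulling back to $V_k\times X$, we find that the restriction $G_k$ of $\mu^*F$ to $V_k\times X$ is an inverse image from $X$.

Now $\pr_*\mu^*F\simeq\lim_k\pr_*G_k$, and the transition maps are equivalences by Lem.~\ref{lconv}(2). Hence the counit $\pr^*\pr_*\mu^*F\to\mu^*F$ is an equivalence on every $V_k\times X$. These opens cover $V\times X$, so $F$ is invariant. \epf

\section{The reconstruction theorem}

\begin{thm}\label{main}
Let $V$ be a separable Banach space of infinite dimension. A category is an $\infty$-topos if and only if it is equivalent to $\Sh_V(Y)$ for some $V$-locale $Y$.
\end{thm}

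\pf We saw in \S 1.2 that $\Sh_V(Y)$ is an $\infty$-topos. Conversely, let $\cE$ be an $\infty$-topos, and write $\cE\simeq\cP(C,\fF)$ as in Thm.~\ref{tfin}. By Thm.~\ref{tcone} and Thm.~\ref{teq} there is a $V$-locale $X$ with $\cP(C)\simeq\Sh_V(X)$.

The inclusion $\Sh_V(X)\subset\Sh(X)$ preserves limits. So each sieve $U\in\fF$ corresponds to an invariant subobject of the final stack, that is, to a $V$-stable open $j_U:\widetilde U\to X$. Let $Y$ be the intersection of these open sublocales. It is a $V$-locale, and its inclusion $i$ in $X$ is equivariant.

By Prop.~\ref{pinv}, a stack $G$ on $Y$ is invariant if and only if $i_*G$ is. By (L3), $\Sh_V(Y)$ is thus the category of those $F\in\Sh_V(X)$ for which all the maps $F\to j_{U*}j_U^*F=F^{\widetilde U}$ are equivalences. For $F$ invariant, the stack $F^{\widetilde U}$ is invariant, again by Prop.~\ref{pinv}. It is therefore also the exponential of $F$ by $\widetilde U$ in $\Sh_V(X)$. Hence $\Sh_V(Y)\simeq\cP(C,\fF)\simeq\cE$. \epf

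The hypothesis on the dimension is already needed for the categories of locally constant stacks studied in \cite{to}.

\begin{prop}\label{sharp}
The $\infty$-topos $\Fun(S^3,\cS)$ of locally constant stacks on the sphere $S^3$ is not equivalent to $\Sh_{\RR^d}(X)$, for any $d$ and any $\RR^d$-locale $X$.
\end{prop}

\pf The category $\Sh_{\RR^d}(X)$ is generated under colimits by the objects $LU=\pr_!\mu^{-1}(U)$, for $U$ open in $X$. We claim that the integral homology sheaves of $LU$ vanish in degrees greater than $d$. Recall that homology sheaves commute with filtered colimits and with inverse images.

The open $\mu^{-1}(U)$ is a filtered union of opens of the form $W=\bigcup_{j=1}^kO_j\times U_j$. The $U_j$ define a map from $X$ to the product $P$ of $k$ Sierpi\'nski spaces, and $W$ is the inverse image of an open of $\RR^d\times P$. By base change, $\pr_!W$ is the inverse image of a stack on $P$ whose stalks are homotopy types of open subsets of $\RR^d$. These have no homology above degree $d$, which proves the claim.

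Suppose that $\Sh_{\RR^d}(X)\simeq\Fun(S^3,\cS)$. The inclusion into $\Sh(X)$ is a conservative inverse image functor. So $\Fun(S^3,\cS)$ is generated under colimits by objects $F$ whose fibre $F_x$ has bounded homology.

The ring $H_*(\Omega_xS^3)=\mathbb{Z}[t]$ has a generator $t$ of degree $2$, which acts naturally on the chain complex $C_*(F_x)$. The functor $F\mapsto C_*(F_x)[t^{-1}]$ preserves colimits and vanishes on these generators. But it does not vanish on the object with fibre $\Omega_xS^3$, corepresented by $x$. This is a contradiction. \epf

\begin{cor}\label{cjt}
Every $\infty$-topos is the category of equivariant stacks on an ordinary open localic groupoid. Every Grothendieck topos is the category of equivariant sheaves of sets for a continuous action of $\ell^2$ on a locale.
\end{cor}

\pf The action groupoid $\ell^2\times Y\rightrightarrows Y$ is open, because the projection is an open map. A Grothendieck topos is the category of $0$-truncated objects of an $\infty$-topos \cite[\S 6.4.5]{htt}, and the $0$-truncated objects of $\Sh_{\ell^2}(Y)$ are the equivariant sheaves of sets. \epf

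\begin{cor}\label{cshape}
Every $\infty$-topos $\cE$ is a full subcategory, stable under all limits and colimits, of the category of stacks on a locale $Y$. In particular $\cE$ and $Y$ have the same shape, and the same cohomology with coefficients in any object of $\cE$.
\end{cor}

\pf The first assertion combines Thm.~\ref{main} and Prop.~\ref{pinv}. Such an embedding preserves constant objects and global sections. \epf

\textit{Remarks:}
\begin{itemize}
\item Applied to the \'etale $\infty$-topos of a scheme, Cor.~\ref{cshape} realizes the \'etale homotopy type, with no truncation or completion, as the shape of a locale. The \'etale stacks are the stacks on this locale which are constant along the orbits of $\ell^2$.

\item Locales cannot be replaced by topological spaces in Thm.~\ref{main}. A point of $Y$ gives a point of $\cE$, and there are non-trivial $\infty$-topoi without points.
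\end{itemize}

\section{Conclusions}

In \cite{to} the homotopy type of a space is carried by a group acting on a point. Theorem \ref{main} gives the opposite description, and gives it for every $\infty$-topos: the group is fixed and contractible, and all the information lies in its action. An action of $\ell^2$ on a locale is a lattice with a coaction satisfying two equations. So an arbitrary $\infty$-topos can be specified without any homotopy coherence.

Two questions remain open here. First, our construction depends on choices and is not functorial. For ordinary topoi, Moerdijk \cite{mo} recovers geometric morphisms from localic groupoids by a calculus of fractions. One may ask whether the $\infty$-category of $\infty$-topoi is a Dwyer--Kan localization of the ordinary category of actions of Banach spaces on locales. Second, Thm.~\ref{main} and Prop.~\ref{sharp} determine which separable Banach spaces present all $\infty$-topoi, and it would be interesting to know the answer for all Polish groups.

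\end{document}
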